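\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hd}{\mathbf H^2}
\newcommand{\HdC}{\mathbf H^2_{\mathbb C}}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Representing homology classes of compact ball quotients by minimal Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact quotient of the complex hyperbolic plane. We prove that every rational class in $H_2(M)$ on which the K\"ahler class vanishes has a positive multiple represented by a connected, smoothly immersed, $\pi_1$-injective minimal Lagrangian surface. Up to multiples, this solves for ball quotients the existence problem studied by Schoen and Wolfson. On the way, we extend the theorem of Liu and Markovi\'c on the homology of hyperbolic 3-manifolds to all closed locally symmetric spaces of rank one. The surfaces are assembled from decorated ideal triangles and their mirror images.
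\end{abstract}

{\small Key words: minimal Lagrangian surfaces, complex hyperbolic geometry, ideal triangulations, homology of lattices.}

{\small AMS classification 53D12, 53C42, 22E40}

\tableofcontents

\section{Introduction}

Let $M$ be a compact K\"ahler--Einstein surface with K\"ahler form $\omega$. A Lagrangian surface in $M$ can only represent a class $\alpha$ such that $\langle\omega,\alpha\rangle=0$, and these classes are called \textit{Lagrangian}. A basic problem is to decide whether they are represented by \textit{minimal} Lagrangian surfaces, in the way that complex curves represent classes of type $(1,1)$.

Schoen and Wolfson approached this problem in \cite{SW} by minimising area among Lagrangian maps. Their minimisers may have conical singular points, and are known to be minimal surfaces only when there is no such point. Wolfson showed in \cite{Wo2} that singular minimisers do occur in K3 surfaces. When the scalar curvature is negative, compact minimal Lagrangian surfaces have been obtained as real loci, in products of curves \cite{Le1}, and by deforming known examples \cite{Le2}. Loftin and McIntosh \cite{LMc} constructed many of them in quotients of $\HdC$ of infinite volume. To our knowledge, the problem has remained open for compact quotients of $\HdC$.

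A second line of work concerns nearly totally geodesic closed surfaces. Kahn and Markovi\'c found such surfaces in every closed hyperbolic 3-manifold \cite{KM1}. Their theorem was extended to the other closed locally symmetric spaces of rank one by Hamenst\"adt \cite{Ha} and by Kahn and Rao \cite{KR}, and to many spaces of higher rank by Kahn, Labourie and Mozes \cite{KLM}. These constructions do not prescribe the homology class. In dimension three, Liu and Markovi\'c \cite{LM} proved that every rational class has a multiple represented by a connected quasi-Fuchsian surface. They relied on the good pants homology of \cite{KM2}.

We have two aims.
\begin{enumerate}
\item We determine which classes are represented by surfaces close to real planes, in any closed locally symmetric space of rank one (Theorem \ref{homology}).
\item We deduce a solution, up to multiples, of the existence problem for all compact ball quotients (Theorem \ref{lagrangian}).
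\end{enumerate}

Let us fix some notation. Throughout, $X$ is a rank one symmetric space of non-compact type, of real dimension at least 3 and of maximal sectional curvature $-1$. We denote by $G$ the identity component of its isometry group, by $\Gamma$ a torsion-free cocompact lattice in $G$, and we set $M=\Gamma\backslash X$. A \textit{real plane} is a totally geodesic plane of curvature $-1$. If $X$ is a complex hyperbolic space, $\omega$ is the K\"ahler form. Otherwise we set $\omega=0$.

\begin{theo}[\textbf{Homology Theorem}]\label{homology}
Let $\alpha\in H_2(M,\Q)$ satisfy $\langle\omega,\alpha\rangle=0$, and let $\eps>0$. There is a minimal immersion $f:S\to M$ of a closed connected oriented surface such that
\begin{enumerate}
\item $f_*[S]$ is a positive multiple of $\alpha$,
\item $f$ is $\pi_1$-injective,
\item the second fundamental form of $f$ has norm at most $\eps$, and every tangent plane of $f$ is $\eps$-close to a tangent plane of a real plane.
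\end{enumerate}
\end{theo}

The hypothesis on $\alpha$ is empty for real hyperbolic manifolds, so Theorem \ref{homology} extends the result of \cite{LM} to all dimensions. In $\HdC$ the real planes are Lagrangian, and a theorem of Wolfson turns the approximate statement (3) into an exact one. This gives our main result.

\begin{theo}[\textbf{Lagrangian Theorem}]\label{lagrangian}
Let $M=\Gamma\backslash\HdC$ be a compact ball quotient. Every Lagrangian class in $H_2(M,\Q)$ has a positive multiple represented by a minimal Lagrangian immersion of a closed connected oriented surface. The immersion can be taken $\pi_1$-injective, with arbitrarily small second fundamental form.
\end{theo}

In particular $H_2(M,\Q)$ is spanned by one complex curve together with minimal Lagrangian surfaces.

The starting point is Will's bending construction \cite{Wi}. There, a representation of a cusped surface group is encoded by an equivariant map on the vertices of an ideal triangulation. Adjacent triangles are exchanged by involutions, the faces come in two colours, and the holonomy around a vertex is triangular, which keeps it under control. We use this scheme inside a fixed lattice. Our triangles are only close to being real, so we take the involution fixing the common edge, as in the ideal triangle groups of \cite{GP}. It preserves a natural measure on triangles, and the two colours become a triangle and its mirror image. The proof then has three main steps.

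\begin{enumerate}
\item Any loop that is almost a geodesic can be traded for loops of a fixed finite set, at a cost linear in its length. This is done with explicit surfaces that we call \textit{ladders} (Proposition \ref{reduction}).
\item Using mirror triangles, we build surfaces that contain a given ladder many times and have comparatively short boundary (Proposition \ref{short}).
\item Boundaries of ladders generate all homological relations between loops (Proposition \ref{functional}). The short boundary can therefore be cancelled exactly, by changing slightly the number of ladders (Theorem \ref{bounding}).
\end{enumerate}

Several ingredients are borrowed. The passage from an invariant measure to a finite gluing is Bowen's \cite{Bo}. Correcting an imbalance by a homological computation is the strategy of \cite{KM2}, and absorbing negative coefficients in a large positive surface is an idea found in \cite{Ca}. Our ladders resemble the hamster wheels of \cite{KW}. Decorated flags come from \cite{FG}, and the automorphism $r$ below is the reflexion of \cite{KLM}. We use neither exponential mixing nor the existence theorems quoted above.

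Section \ref{framed} introduces framed surfaces and ladders. Section \ref{triangles} deals with ideal triangles and contains the second step. The third step is carried out in Section \ref{secbounding}, and Theorems \ref{homology} and \ref{lagrangian} are proved in Section \ref{secproof}. Section \ref{remarks} gives two complements and says what is left open.

\section{Framed surfaces}\label{framed}

The letter $C$ denotes constants depending only on $M$, which may change from line to line. All the tolerances $\eps,\delta,\delta',\delta''$ are assumed to be smaller than a constant depending only on $M$.

\subsection{Real planes and frames}

Fix a real plane $\Hd\subset X$ and a point $o\in\Hd$. Let $K$ be the stabiliser of $o$, and $H\simeq\mathrm{PSL}(2,\R)$ the subgroup of $G$ generated by the transvections of $\Hd$. We identify $H$ with the unit tangent bundle of $\Hd$. Right multiplication by $a_t=\exp(t\xi)$ is the geodesic flow, and right multiplication by $k_\theta\in K$ rotates vectors by the angle $\theta$. We write $w=k_\pi$.

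The eigenvalues of $\mathrm{ad}\,\xi$ on $\mathfrak g$ are integers. Let $L$ be the centraliser of $\xi$, and $N$, $N^-$ the subgroups corresponding to the positive and the negative eigenvalues. Multiplication by $(-1)^j$ on the eigenspace of eigenvalue $j$ defines an involutive automorphism $r$ of $G$. It fixes $L$ pointwise, fixes $w$, and preserves $N$ and $H$. On $H$ it is induced by the reflection of $\Hd$ in the axis of $a_t$. Since $\dim X\geq3$, this reflection of $\Hd$ is also the restriction of some $\kappa\in K$.

We give $\mathfrak g$ the inner product defined by the Killing form and the Cartan involution at $o$. It is invariant under $K$ and $r$. Let $d$ be the associated left-invariant distance on $G$, and on the frame bundle $\F=\Gamma\backslash G$. For $z\in\Hd$ we set
$$d_z(g,g')=d(gx,g'x),\qquad\mbox{where $x\in H$ is any unit vector at $z$.}$$
The ratio of $d_z$ to $d_{z'}$ is bounded in terms of the distance from $z$ to $z'$. The flow $a_t$ is mixing on $\F$ by the Howe--Moore theorem \cite{HM}.

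\begin{lem}\label{bundle}
With real coefficients, $H^1(M)\to H^1(\F)$ is an isomorphism, and the kernel of $H^2(M)\to H^2(\F)$ is spanned by $[\omega]$.
\end{lem}

\begin{proof}
The principal $K$-bundle $\F\to M$ gives an exact sequence
$$0\to H^1(M)\to H^1(\F)\to H^1(K)\to H^2(M)\to H^2(\F).$$
If $X$ is not complex hyperbolic, $K$ is semisimple and $H^1(K)=0$. If it is, $K=\mathrm U(n)$. The generator of $H^1(K)$ is then mapped to $c_1(M)$, which is a non-zero multiple of $[\omega]\neq0$.
\end{proof}

\subsection{Framings and loops}

Let $S$ be a connected oriented hyperbolic surface whose boundary is geodesic or empty. We view its universal cover $\tilde S$ as a closed convex subset of $\Hd$, and $\pi_1(S)$ as a subgroup of $H$.

\begin{defi}
A \textit{framing} of $S$ consists of a representation $\rho:\pi_1(S)\to\Gamma$ and a map $g:\tilde S\to G$ such that $g(\gamma z)=\rho(\gamma)g(z)\gamma^{-1}$. It is an \textit{$\eps$-framing} if $g$ is locally Lipschitz and its derivative at almost every $z$ has norm at most $\eps$ for $d_z$. An \textit{$\eps$-surface} is a compact surface with an $\eps$-framing.
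\end{defi}

A framing defines a map $f:S\to M$ by $f(z)=\Gamma g(z)z$. It also defines a map $\Phi$ from the unit tangent bundle of $S$ to $\F$, by $\Phi(x)=\Gamma g(z)x$ for $x$ based at $z$. Conversely, any Lipschitz map $\Phi$ commuting with the rotations $k_\theta$ comes from a framing. For a 2-form $\Omega$ on $M$, we write $\int_S\Omega$ for the integral of $f^*\Omega$.

\begin{lem}\label{inject}
For an $\eps$-surface, $\rho$ is injective.
\end{lem}

\begin{proof}
Let $\gamma\neq1$ have length $\ell$, and let $xa_t$ be the unit tangent vector of its axis, based at $z_t$. Set $h(t)=g(z_t)xa_t$. Each $h(k)^{-1}h(k+1)$ is $C\eps$-close to $a_1$. Now $\Ad(a_1)$ strictly preserves and expands a cone around its top eigenspace, and so does any nearby element. Hence $h(t)$ is unbounded. As $h(j\ell)=\rho(\gamma)^jh(0)$, we get $\rho(\gamma)\neq1$.
\end{proof}

\begin{lem}\label{oper}
\begin{enumerate}
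\item An $\eps$-framing given on a convex subsurface, or along a geodesic, extends to a $C\eps$-framing of a collar of bounded width.
\item Let $\Phi_1$ and $\Phi_2=\Phi_1\exp(V)$ be $\eps$-framings over an open set, with $|V|\leq\eps$. Let $\chi$ be a $C$-Lipschitz function on that set, with values in $[0,1]$. Then $\Phi_1\exp(\chi V)$ is a $C\eps$-framing.
\item Let $g_0$ be a Borel framing with $d_z(g_0(z),g_0(z'))\leq\eps$ whenever $z,z'$ are at distance at most 1. There is a smooth $C\eps$-framing $g$ with the same $\rho$ and the following property. On the unit ball about any $z$, the map $g$ is $C\eps$-close to the constant $g_0(z)$ in the $C^4$ norm defined by $d_z$.
\item Choose some boundary components of an $\eps$-surface. One can make their lengths rational by an arbitrarily small change of the hyperbolic structure, and obtain a $2\eps$-surface. The other boundary components and their framings are unchanged.
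\end{enumerate}
\end{lem}

\begin{proof}
For (1), compose $g$ with the nearest point projection. For (2), note that $g_1^{-1}g_2$ is $C\eps$-close to 1 and has derivative at most $C\eps$ for $d_z$.

For (3), extend $g_0$ to $\Hd$ by the nearest point projection. Let $g(z)$ be the centre of mass for $d_z$ of the values of $g_0$, weighted by a fixed smooth radial density on the ball of radius $1/2$ about $z$. This is equivariant. The centre of mass solves a non-degenerate equation that is smooth in $z$, and it is constant when $g_0$ is. This gives the estimate.

For (4), vary the chosen lengths in Fenchel--Nielsen coordinates. The unit tangent bundles of the resulting smooth family of surfaces can be identified by a smooth family of diffeomorphisms that commute with rotations and reparametrise the boundary geodesics linearly. The pulled-back framing has tolerance $\eps+o(1)$.
\end{proof}

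\begin{defi}
An \textit{$\eps$-loop} of length $\ell$ is a Lipschitz map $c:\R/\ell\Z\to\F$ with $|c^{-1}c'-\xi|\leq\eps$, considered up to translation of the parameter. Its \textit{reverse} is the $\eps$-loop $\bar c(t)=c(-t)w$, and $c^k$ denotes its $k$-fold cover. A \textit{chain} is an element of the $\Q$-vector space generated by the loops of rational length, modulo the relations $\bar c=-c$ and $c^k=kc$.
\end{defi}

No loop is its own reverse, since $w$ has no fixed point on $\F$. The loop $\bar c$ is homotopic in $\F$ to $c$ run backwards, so a chain has a class in $H_1(\F,\Q)=H_1(M,\Q)$. Each boundary component of an $\eps$-surface $S$, oriented with $S$ on its left, defines an $\eps$-loop. If all their lengths are rational, their sum is a null-homologous chain $\partial S$.

\subsection{Gluing}

\begin{defi}
An \textit{$\eps$-system} is a finite sum $Z=\sum s_jS_j$ with $s_j\in\Q_{>0}$, where the $S_j$ are connected $\eps$-surfaces with non-empty boundary and rational boundary lengths. It is \textit{closed} if $\partial Z=0$. It is \textit{linked} if it cannot be split into two parts whose boundary components cover no common loop, up to reversal.
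\end{defi}

\begin{lem}\label{glue}
Let $Z=\sum s_jS_j$ be an $\eps$-system. There are an integer $D>0$ and a possibly disconnected $\eps$-surface $S$, glued from finite covers of the $S_j$ of total degree $Ds_j$, whose boundary is $D\,\partial Z$ without cancellation. If $Z$ is closed and linked, $S$ can be taken closed and connected.
\end{lem}

\begin{proof}
Each boundary component covers a primitive loop with some degree $d_i$. Let $D_0$ be a large common multiple of these degrees. Capping the components by cone points of orders $D_0/d_i$ turns $S_j$ into a hyperbolic orbifold, which has a finite manifold cover. Thus $S_j$ has a connected cover of positive genus in which every boundary component covers its primitive loop exactly $D_0$ times. Take numbers of copies of these covers that restore the proportions $s_j$. Then glue components $c^{D_0}$ to components $\bar c^{D_0}$ for as long as possible. The maps $\Phi$ agree along the gluing curves, so the result is an $\eps$-surface.

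Suppose that $Z$ is closed and linked, and that $S$ is disconnected. Then two components of $S$ contain gluing curves carrying the same loop. Choose a non-separating curve inside each piece, and pass to the double cover dual to the union of these curves. Every piece lifts to a connected piece and every gluing curve has two lifts, so all gluing curves become non-separating. Cut along the two curves carrying the same loop, and reglue crosswise. This reduces the number of components, and we conclude by induction.
\end{proof}

A closed system therefore has a class $[Z]=f_*[S]/D\in H_2(M,\Q)$, on which a closed form $\Omega$ takes the value $\int_Z\Omega=\sum s_j\int_{S_j}\Omega$.

\subsection{Ladders}

For a large integer $\lambda$, consider the pair of pants with cuffs of lengths $1$, $1$ and $\lambda$. Its \textit{long seam} joins the two unit cuffs and has length $R=\lambda/2+O(1)$. The lengths of the two \textit{short seams} stay in a compact subset of $(0,\infty)$ as $\lambda\to\infty$.

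For $n\geq2$, the \textit{ladder} of length $n$ is the $n$-fold cyclic cover in which the unit cuffs lift to two \textit{rims} of length $n$, and the third cuff lifts to $n$ \textit{inner cuffs} of length $\lambda$. Let $\sigma_k$, $k\in\Z/n$, be the lifts of the long seam. We parametrise the rims so that $\sigma_k$ goes from the point $k$ of the first rim to the point $-k$ of the second.

The short seams cut the ladder into $n$ \textit{rungs}. The $k$-th rung is a right-angled octagon that contains $\sigma_k$ and lies within bounded distance of it. The long seams cut the ladder into $n$ \textit{cells}. The $k$-th cell lies between $\sigma_k$ and $\sigma_{k+1}$, and contains one inner cuff and two short seams.

Fix $\delta>0$. By mixing and compactness, we may choose $\lambda\geq1/\delta$ so large that for all $p,q\in\F$ there is a point $y(p,q)\in\F$ with
$$d\big(y(p,q),\,pk_{\pi/2}\big)\leq\delta,\qquad d\big(y(p,q)a_R,\,qk_{-\pi/2}\big)\leq\delta.$$
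We fix $\lambda$ and the function $y$. A \textit{$\delta'$-pseudo-orbit} is a periodic sequence $(p_k)$ in $\F$ with $d(p_ka_1,p_{k+1})\leq\delta'$.

\begin{prop}\label{ladder}
Let $\delta\leq\delta'\leq\delta''$. Let $p,q$ be $\delta'$-pseudo-orbits of period $n$. Let $c,c'$ be $\delta''$-loops of length $n$ such that $d(c(k),p_k)\leq\delta''$ and $d(c'(k),q_k)\leq\delta''$ for all $k$. Then the ladder has a $C\delta''$-framing with rims $c,c'$ and inner loops $e_k$, with the following properties.
\begin{enumerate}
\item The loop $e_k$ is a $C\delta'$-loop depending only on $p_k,p_{k+1},q_{-k},q_{-k-1}$. It follows orbits of $a_t$ outside two intervals of length 1 whose midpoints are $\lambda/2$ apart.
\item On the $k$-th cell, the framing depends only on these four points and on the arcs of $c$ and $c'$ bounding the cell.
\item Changing $c$ changes the framing by at most $C\delta''$, and only in a collar of the first rim.
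\end{enumerate}
\end{prop}

\begin{proof}
Let $x_k$ be the initial vector of $\sigma_k$. Near the $k$-th rung, set
$$\Phi_k(x)=y(p_k,q_{-k})\,x_k^{-1}x.$$
This is a framing with constant $g$. The short seams are at bounded distance from the endpoints of the $\sigma_k$. So $\Phi_k$ and $\Phi_{k+1}$ are $C\delta'$-close near the two short seams of the $k$-th cell. We join them there by Lemma \ref{oper}(2).

Near each rim, the result is $C\delta''$-close to the extension of $c$ or $c'$ given by Lemma \ref{oper}(1). We interpolate once more, in collars of the rims that avoid the inner cuffs. All the cut-off functions are lifted from the pair of pants. The three properties can be read off the construction. For (2), note that the $\sigma_k$ are orthogonal to the rims.
\end{proof}

\begin{prop}\label{reduction}
There is a finite set $E$ of $C\delta$-loops with the following property. Let $\delta'\geq\delta$, and let $c$ be a $\delta'$-loop of rational length $\ell$. Then there is a $C\delta'$-system $W$ with $\partial W=c+z$, where $z$ is a positive combination of elements of $E$ whose coefficients add up to at most $\lambda\ell$.
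\end{prop}

The point is that the tolerance of $E$ does not depend on $\delta'$.

\begin{proof}
Let $j$ be such that $j\ell$ is an integer greater than 1. Take a ladder with both rims equal to $c^j$, using the pseudo-orbit $(c(k))$, and give it the weight $1/(2j)$. Its boundary is $c$ plus inner loops of total weight $\ell/2$.

Let $e$ be one of these inner loops. Centre the parameter at one of its two exceptional intervals. Then $e(t)=ya_t$ on $[-\lambda/4,-1]$ and $e(t)=yha_t$ on $[1,\lambda/4]$, with $h$ within $C\delta'$ of 1. Write $h=n^-ln$ with $n^-\in N^-$, $l\in L$ and $n\in N$ within $C\delta'$ of 1. On $[-\lambda/4,\lambda/4]$, replace $e$ by
$$t\longmapsto y\,n^-\exp\Big(\big(\tfrac12+\tfrac{2t}{\lambda}\big)\log l\Big)a_t .$$
This path stays within $C\delta'$ of $e$, and its velocity is within $C/\lambda$ of $\xi$. At both ends it is within $Ce^{-\lambda/4}$ of $e$, because $a_{-t}na_t$ and $a_tn^-a_{-t}$ tend to 1 at the rate $e^{-t}$. Do the same at the other interval.

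Fix a finite $\delta$-dense subset of $\F$. Sample the new path at integer times, and round to this subset. As $\lambda\geq1/\delta$, we get a $C_0\delta$-pseudo-orbit within $C\delta'$ of $e$, with $C_0$ depending only on $M$. The same holds for $\bar e$.

Let $E$ be the set of inner loops of ladders built on $C_0\delta$-pseudo-orbits in the finite subset. By Proposition \ref{ladder}, $E$ is a finite set of $C\delta$-loops, and there is a $C\delta'$-framed ladder with both rims equal to $\bar e$ and with $\lambda$ inner loops in $E$. Adding these ladders, each with half the weight of $e$, gives $W$.
\end{proof}

\section{Decorated ideal triangles}\label{triangles}

\subsection{The mirror image of a triangle}

The space of horocycles of $\Hd$ is $H/(H\cap N)$. It embeds in the space $\D=G/N$ of \textit{decorated flags}. The space $\D$ has a $G$-invariant measure, which $r$ preserves.

A \textit{shape} is a triple $u=(u_1,u_2,u_3)$ of horocycles with distinct centres, up to the action of $H$. We denote by $\bar u$ its image under a reflection of $\Hd$. In this section all shapes lie in a compact set that will be fixed, independently of everything else, in Step 1 of the proof of Proposition \ref{short}.

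\begin{defi}
Let $z$ be the incentre of the ideal triangle spanned by the centres of the $u_i$. A \textit{$\delta$-triangle} of shape $u$ is a triple $v\in\D^3$ such that $v_i=g_iu_i$, for some $g_i\in G$ with $d_z(g_i,g_j)<\delta$.
\end{defi}

The $\delta$-triangles of shape $u$ form a $G$-invariant open set $T(u,\delta)$.

Normalise $u$ so that $u_1=N$ and $u_2=a_swN$. Since $N^-LN$ is open in $G$, with unique factorisation, the map
$$(h,l)\longmapsto(hu_1,hlu_2)$$
is a diffeomorphism from $G\times L$ onto an open subset of $\D^2$. The side $(v_1,v_2)$ of a $\delta$-triangle is the image of a pair $(h,l)$ with $l$ within $C\delta$ of 1 and $h$ within $C\delta$ of the $g_i$. In particular $\Gamma$ acts freely and properly on $T(u,\delta)$, and the quotient has finite volume. Modulo $\Gamma$, a \textit{side} consists of the number $s$ and a point $(\Gamma h,l)$ in a bounded subset of $\F\times L$.

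\begin{lem}\label{mirror}
For each pair of indices $i\neq j$, there is a $G$-equivariant, measure-preserving bijection $T(u,\delta)\to T(\bar u,\delta)$ that does not change $v_i$ and $v_j$.
\end{lem}

\begin{proof}
Say $(i,j)=(1,2)$. With $h$ as above, set $v_k'=h\,r(h^{-1}v_k)$. As $r$ fixes $u_1$ and $lu_2$, we have $v_1'=v_1$ and $v_2'=v_2$. Moreover $v_k'=h\,r(h^{-1}g_k)\,r(u_k)$, and $r$ carries $d_z$ to the corresponding distance at the reflected point. Thus $v'$ is a $\delta$-triangle of shape $\bar u$. For fixed $v_1$ and $v_2$, the map $v_3\mapsto v_3'$ is a measure-preserving involution of $\D$.
\end{proof}

\subsection{From triangles to framings}

Let $\Sigma$ be a hyperbolic surface glued from finitely many ideal triangles, with some sides left free, and with a horocycle chosen at each vertex. The \textit{fan} of a vertex is the sequence of corners around it. Assume that each fan is a finite sequence ending at two free sides, so that $\Sigma$ has no cusp.

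Following \cite{Wi}, we call \textit{$\delta$-realization} of $\Sigma$ a pair $(\phi,\rho)$ of the following kind. The map $\rho:\pi_1(\Sigma)\to\Gamma$ is a representation. The map $\phi$ is a $\rho$-equivariant map from the vertices of $\tilde\Sigma$ to $\D$. It sends each face to a $\delta$-triangle whose shape is that of the face.

\begin{lem}\label{realization}
A $\delta$-realization defines a $C\delta$-framing of $\Sigma$, where $C$ does not depend on the lengths of the fans. At points of a face that lie outside its three horoballs, this framing is $C\delta$-close to the elements $g_i$ attached to the face.
\end{lem}

\begin{proof}
For each face $t$, choose elements $g_{t,i}$ as in the definition of a $\delta$-triangle, in an equivariant way. For $z\in t$, set $g_0(z)=g_{t,i}$, where $i$ is a vertex whose horoball is at the least signed distance from $z$. We check the hypothesis of Lemma \ref{oper}(3).

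The elements attached to two adjacent faces are $C\delta$-close at their incentres, because all of them are close to the element $h$ of the common side. A unit segment that is not deep inside a horoball meets boundedly many faces, at bounded distance from their incentres. This settles the case of such segments.

Now consider a unit segment starting at a point $z$ deep inside a horoball. It stays in the fan of that vertex. Normalise so that the horocycle and its image under $\phi$ are both $N$, and let $z$ have height $Y\geq1$ in the upper half-plane. All the elements $g_{t,i}$ at this vertex lie in $N$. For two consecutive faces $t,t'$, we have
$$g_{t,i}^{-1}g_{t',i}=n(s_t)\,\nu\,n(-s_t),$$
where $n(s)\in H$ is the horizontal translation by $s$, the number $s_t$ is the abscissa of the incentre of $t$, and $\nu\in N$ is within $C\delta$ of 1. Conjugating by the frame $n(s)a_{\log Y}$ at $z$ gives
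$$n\Big(\frac{s_t-s}{Y}\Big)\;a_{-\log Y}\,\nu\,a_{\log Y}\;n\Big(\frac{s-s_t}{Y}\Big).$$
If the segment meets $t$, then $|s_t-s|\leq CY$, so this element is within $C\delta/Y$ of 1. The faces have widths bounded below, so the segment meets at most $CY$ of them. The total variation of $g_0$ along the segment is therefore at most $C\delta$.
\end{proof}

\subsection{Surfaces with short boundary}

The \textit{total length} of a positive combination $\sum s_jc_j$ of loops is $\sum s_j\ell(c_j)$.

\begin{prop}\label{short}
Let $P$ be a ladder with a $\delta$-framing, and let $\eta>0$. There is a $C\delta$-system $Y$ such that $\partial Y=-\partial P+b$, where $b$ is a positive combination of $C\delta$-loops of total length at most $\eta$.
\end{prop}

\begin{proof}
\textbf{Step 1: the crown of $P$.} In each rung, mark the eight corners, and the points dividing each of the two long sides into $\lambda$ equal parts. Corresponding points of the two long sides are at bounded distance from each other. Hence a zigzag gives a triangulation of $P$, with the marked points as vertices, whose edge lengths and valences are bounded. As the ladder has at least two rungs, every triangle has three distinct vertices in $P$.

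For a marked point $p\in\partial\tilde P$, consider the ray leaving $\tilde P$ orthogonally at $p$. Let $u_p$ be the horocycle through $p$ centred at the endpoint of this ray. The rays are disjoint. So, replacing each triangle by the ideal triangle with the corresponding centres, we obtain an invariant ideal triangulation of a convex set. We call the quotient the \textit{crown}. It has finitely many faces, some free sides, and fans of bounded length. It contains a collar of $P$ of definite width, because consecutive marked points are at distance at most 1.

Two vertices of a triangle are at bounded distance. They lie either on different boundary geodesics, or on the same one at distance at least $1/2$. In both cases, the centres of their horocycles are seen from either vertex under a definite angle. The shapes of the faces and their mirror images thus lie in a compact set independent of $P$ and $\lambda$. This is the compact set announced above.

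Let $(\rho,g)$ be the framing of $P$. Then $p\mapsto g(p)u_p$ is a $\delta'$-realization of the crown, with $\delta'=C\delta$. It remains one if, for each marked point of $P$, the flag $g(p)u_p$ moves in a small open set $U_p\subset\D$. We call \textit{decorated crown} any of the realizations parametrised by $\prod U_p$.

\medskip
\noindent\textbf{Step 2: a balanced measure.} Orient each side of a triangle so that the triangle lies on its left. Call a measure on sides \textit{balanced} if it is invariant under reversal of orientation.

For each face $t$ of the crown, of shape $u$, let $\mu_t$ and $\bar\mu_t$ be the volumes of $\Gamma\backslash T(u,\delta')$ and $\Gamma\backslash T(\bar u,\delta')$. A shape and its mirror image lie on opposite sides of corresponding edges. So, by Lemma \ref{mirror}, the distribution of the sides under $\mu_t+\bar\mu_t$ is balanced.

Give the decorated crowns the product measure, and let $\nu_t$ be the resulting distribution of the face $t$. The three vertices of $t$ vary independently, so $\nu_t$ has bounded density with respect to $\mu_t$. After scaling the measure on crowns, we may assume that $\nu_t\leq\mu_t$ for all $t$.

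Now consider two kinds of \textit{pieces}: decorated crowns with this measure, and single triangles with the measure $\sum_t(\mu_t-\nu_t+\bar\mu_t)$. An interior edge of a crown occurs once with each orientation. Hence the distribution of the free sides of the pieces is balanced.

\medskip
\noindent\textbf{Step 3: a finite surface.} Let $m$ be a large integer. Partition the bounded set of sides into finitely many Borel sets that are permuted by reversal. We require that $s$ be constant on each set, and that their diameters be very small in terms of $m$.

The \textit{type} of a piece consists of its underlying hyperbolic surface, with its horocycles, and of the sets containing its free sides. There are finitely many types. By Step 2, their masses solve a homogeneous linear system with integer coefficients, which says that each set of the partition occurs as often as its reverse. As in \cite{Bo}, there is then a solution in non-negative integers, with the same support and almost the same proportions. We double it, so that sides can also be paired within a set equal to its own reverse.

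Take that many copies of one piece of each type. Glue their free sides in pairs, matching the horocycles. We obtain a cusped hyperbolic surface containing $k$ crowns and at most $Bk$ faces. Here $B$ depends on $P$, but not on $m$ or on the partition.

\medskip
\noindent\textbf{Step 4: cutting the cusps open.} Free groups are residually finite, so we may pass to a finite cover in which every cusp has at least $m$ corners. From now on $k$ is the total degree of the covers of crowns contained in the surface. The bound $Bk$ on the number of faces still holds.

Cut along edges so as to divide every fan into arcs of at most $2m$ corners. This takes at most $CBk/m$ cuts. We can avoid the interior edges of the crowns, since their fans have bounded length. Call $\Sigma$ the resulting surface.

Discard the components of $\Sigma$ with abelian fundamental group, which contain no crown. Let $\Sigma_0$ be the union of the convex cores of the others. It is compact, has geodesic boundary, and contains the covers of $P$. Each of its boundary components is homotopic to a curve that follows free sides and crosses each fan at height $m$. Hence
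\begin{equation}\label{length}
\ell(\partial\Sigma_0)\leq CBk\,\frac{\log m}{m}.
\end{equation}

\noindent\textbf{Step 5: the framing.} In the universal cover of a component of $\Sigma$, the pieces form a tree. Lift their decorations to $\D$ one after the other, so that glued sides are close. Since $\Gamma$ acts freely and cocompactly on $G$, each lift is determined by the previous one. This defines a representation of the fundamental group in $\Gamma$.

Each corner now carries a decorated flag. A fan has at most $2m$ corners, and the partition is very fine in terms of $m$. So the flags in one fan are as close as we wish, as seen from any face of that fan. Choosing one of them for each vertex, equivariantly, gives a $2\delta'$-realization of $\Sigma$.

Lemma \ref{realization} now provides a $C\delta$-framing of $\Sigma$. On the collars of the covers of $P$, it is $C\delta$-close to the extension of the given framing. By Lemma \ref{oper}(2), we may assume that it equals the given framing on these covers.

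Remove the covers of $P$ from $\Sigma_0$, and make the lengths of the components of $\partial\Sigma_0$ rational by Lemma \ref{oper}(4). Let $Y$ be the result, with weight $1/k$. Then $\partial Y=-\partial P+\partial\Sigma_0/k$. We conclude by (\ref{length}), taking $m$ large.
\end{proof}

\section{The bounding theorem}\label{secbounding}

\subsection{Linear functions of loops}

In this subsection $\delta$ and $\lambda$ are fixed as in the construction of ladders.

\begin{prop}\label{functional}
There is a constant $C_1$ with the following property. Let $\delta'\geq\delta$, and let $\Omega$ be a closed 2-form on $M$. Let $F$ be a $\Q$-linear real function on chains such that
$$F(\partial P)=\int_P\Omega\qquad\mbox{for every $C_1\delta'$-framed ladder $P$.}$$
Then the following hold.
\begin{enumerate}
\item The class of $\Omega$ is a multiple of $[\omega]$.
\item If $\Omega=0$, then $F$ vanishes on every null-homologous chain of $\delta'$-loops.
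\end{enumerate}
\end{prop}

\begin{proof}
We also write $\Omega$ for the pull-back to $\F$. Call $(x,y)$ a \textit{step} if $d(xa_1,y)\leq\Lambda\delta'$. The constant $\Lambda$ is chosen so large that all the pairs used below are steps.

If $y=xa_1\exp(V)$ with $V$ small, let $\gamma_{x,y}$ be the path $xa_t\exp(tV)$, $0\leq t\leq1$. For a periodic sequence $p$ of steps, the concatenation $c_p$ of these paths is a $C\delta'$-loop. By mixing, any two points are joined by a finite sequence of steps.

\medskip
\noindent\textbf{Step 1: $F$ is a sum over steps.} Fix a periodic sequence of steps $q$, of period $m\geq2$. Given $p$ of period $n$, consider the $m$ ladders of length $nm$ built on $p$ and on the $m$ shifts of $q$, with rims $c_p^m$ and $c_q^n$.

For a cell, let $A$ be the integral of $\Omega$ over the cell minus the value of $F$ on its inner loop. By Proposition \ref{ladder}, $A$ depends only on one step of $p$ and one step of $q$. Adding the hypothesis over the $m$ ladders gives
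$$m\big(mF(c_p)+nF(c_q)\big)=m\sum_{k\in\Z/n}\ \sum_{i\in\Z/m}A(p_k,p_{k+1};q_{i-1},q_i).$$
Hence there is a function $\psi$ of steps, independent of $p$, such that
\begin{equation}\label{sum}
F(c_p)=\sum_{k\in\Z/n}\psi(p_k,p_{k+1}).
\end{equation}

\noindent\textbf{Step 2: small deformations.} Let $c$ be a $C\delta'$-loop of length $n$, with $c(k)$ within $C\delta'$ of $p_k$. Replacing the rim $c_p$ by $c$ does not change the other boundary components of a ladder. By Proposition \ref{ladder}(3) and Stokes' theorem, $F(c)-F(c_p)$ is the integral of $\Omega$ over the thin annulus with boundary $c-c_p$.

Suppose that $(x,y)$, $(y,z)$, $(x,y')$ and $(y',z)$ are steps. Close up both two-step paths by the same sequence of steps from $z$ to $x$. Then (\ref{sum}) gives
\begin{equation}\label{diamond}
\psi(x,y)+\psi(y,z)-\psi(x,y')-\psi(y',z)=\int_\Delta\Omega,
\end{equation}
where $\Delta$ is a thin disc with boundary $\gamma_{x,y}+\gamma_{y,z}-\gamma_{x,y'}-\gamma_{y',z}$.

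\medskip
\noindent\textbf{Step 3: the case $\Omega=0$.} Let $x,y,z,x'$ denote points within $C\delta'$ of each other. By (\ref{diamond}),
\begin{equation}\label{indep}
\psi(x,ya_1)+\psi(ya_1,x'a_2)\quad\mbox{does not depend on $y$.}
\end{equation}
It follows that $\psi(x,za_1)-\psi(x,ya_1)$ does not depend on $x$. Comparing its values at $x$ and at $y$, we see that
$$\beta(x,y)=\psi(x,ya_1)-\psi(y,ya_1)$$
satisfies $\beta(x,z)=\beta(x,y)+\beta(y,z)$. So $\beta$ can be summed along paths, and it defines a class in $H^1(\F,\R)$.

Set $\psi_0(x)=\psi(x,xa_1)$. Taking $x'=z$ in (\ref{indep}), and comparing $y=x$ with $y=z$, we get
$$\psi_0(x)+\beta(xa_1,za_1)=\beta(x,z)+\psi_0(z).$$
The sum $I(x)$ of $\beta$ along the orbit from $x$ to $xa_1$ satisfies the same identity. As $\F$ is connected, $\psi_0-I$ is a constant $\mu$.

Let $c$ be a $\delta'$-loop of integer length $n$. Put $p_k=c(k)$ and $y_k=p_{k+1}a_{-1}$. By Step 2 and (\ref{sum}),
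$$F(c)=\sum_k\big(\beta(p_k,y_k)+I(y_k)+\mu\big)=\langle\beta,c\rangle+n\mu.$$
Applying this to $\bar c=-c$ shows that $\mu=0$. Passing to covers, we get $F(c)=\langle\beta,c\rangle$ for every $\delta'$-loop of rational length. With Lemma \ref{bundle}, this proves (2).

\medskip
\noindent\textbf{Step 4: the general case.} Let $[x,y]$ be the short geodesic from $x$ to $y$. Let $\Delta(x,y)$ be a thin disc with boundary $[x,y]+\gamma_{y,ya_1}-\gamma_{x,ya_1}$. We now define
$$\beta(x,y)=\psi(x,ya_1)-\psi(y,ya_1)+\int_{\Delta(x,y)}\Omega,$$
and claim that
\begin{equation}\label{cobound}
\beta(x,y)+\beta(y,z)-\beta(x,z)=\int_{[x,y,z]}\Omega,
\end{equation}
where $[x,y,z]$ is a small disc bounded by the three geodesics.

Lift the paths and discs to a contractible neighbourhood in $G$ of an orbit segment of length 2, and write $\Omega=d\vartheta$ there. Subtract from $\psi(x,y)$ the integral of $\vartheta$ along $\gamma_{x,y}$, and from $\beta(x,y)$ its integral along $[x,y]$. This removes the terms in $\Omega$ from (\ref{diamond}), from the definition of $\beta$, and from (\ref{cobound}). The claim thus follows from the first computation of Step 3.

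Every class in $H_2(\F)$ is represented by a cycle made of such small discs. By (\ref{cobound}), $\Omega$ has zero integral on it. Hence $\Omega$ is exact on $\F$, and Lemma \ref{bundle} gives (1).
\end{proof}

\subsection{Null-homologous chains bound}

\begin{theo}[\textbf{Bounding Theorem}]\label{bounding}
Every null-homologous chain of $\delta$-loops is the boundary of a $C\delta$-system.
\end{theo}

Note that the coefficients of a system are positive.

\begin{proof}
Let $E$ be given by Proposition \ref{reduction}, and let $V$ be the finite-dimensional space of null-homologous chains in the span of $E$. By Proposition \ref{functional}(2) and duality, $V$ lies in the span of the boundaries of $C\delta$-framed ladders. We may therefore fix such ladders $P_1,\dots,P_s$, and linear forms $t_i:V\to\Q$, with
$$z=\sum_it_i(z)\,\partial P_i\qquad\mbox{for all }z\in V.$$

Let $b$ be the given chain. Using reverses, write it as a positive combination of loops. Proposition \ref{reduction} gives a $C\delta$-system $W_0$ with $\partial W_0=b+z_0$, and $z_0\in V$.

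Given $\eta>0$, Proposition \ref{short} gives $C\delta$-systems $Y_i$ with $\partial Y_i=-\partial P_i+b_i$, where $b_i$ has total length at most $\eta$. Apply Proposition \ref{reduction} to the reverses of the loops in the $b_i$. We obtain a $C\delta$-system $W$ with
$$\partial W=-\sum b_i+z_1,$$
where $z_1$ is a positive combination of elements of $E$ whose coefficients add up to at most $s\lambda\eta$. Since $z_1=\partial(W+\sum Y_i+\sum P_i)$, it belongs to $V$.

Neither $E$, $\lambda$, $s$ nor the $t_i$ depend on $\eta$. So we can choose $\eta$ and a rational $\tau>0$ so small that the numbers $\tau_i=t_i(z_1+\tau z_0)$ satisfy $|\tau_i|<1$. Then
$$\tau W_0+W+\sum_iY_i+\sum_i(1-\tau_i)P_i$$
is a $C\delta$-system. Its boundary is $\tau b+\tau z_0+z_1-\sum\tau_i\,\partial P_i=\tau b$. It remains to divide by $\tau$.
\end{proof}

\section{The homology theorem and the Lagrangian theorem}\label{secproof}

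\subsection{Framed representatives}

\begin{prop}\label{represent}
Let $\eps>0$ and $\alpha\in H_2(M,\Q)$ with $\langle\omega,\alpha\rangle=0$. A positive multiple of $\alpha$ is represented by a closed connected $C\eps$-surface.
\end{prop}

\begin{proof}
\textbf{Step 1: $\omega$ vanishes on closed framed surfaces.} We may assume that $X$ is complex hyperbolic. The map $\Phi$ reduces the structure group of $f^*TM$ to the rotations $k_\theta$, which have determinant 1 in $\mathrm U(n)$. Hence $c_1(M)$ vanishes on $f_*[S]$, and so does $\omega$.

\medskip
\noindent\textbf{Step 2: there is no other obstruction.} Let $\Omega$ be a closed 2-form whose integral over every closed $\eps$-system is zero. Let $\delta$ be much smaller than $\eps$.

Let $Z^+$ and $Z^-$ be $C_1\delta$-systems with the same boundary. By Theorem \ref{bounding}, there is an $\eps$-system $Y$ with $\partial Y=-\partial Z^+$. Both $Z^++Y$ and $Z^-+Y$ are closed, so $\int_{Z^+}\Omega=\int_{Z^-}\Omega$.

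Consequently, $\partial P\mapsto\int_P\Omega$ is a well-defined linear function on the span of the boundaries of $C_1\delta$-framed ladders. Extend it linearly to all chains. Proposition \ref{functional}(1) shows that $[\Omega]$ is a multiple of $[\omega]$. With Step 1, this proves that the classes of closed $\eps$-systems span the kernel of $\omega$ in $H_2(M,\Q)$.

\medskip
\noindent\textbf{Step 3: signs.} If $S$ is an $\eps$-surface, reverse its orientation and replace $\Phi$ by $\Phi\kappa$. This gives an $\eps$-surface $S^*$ with the same map $f$. A boundary loop $c$ becomes the reverse of $c\kappa$. So if $Z$ is a closed system, $Z^*$ is closed and $[Z^*]=-[Z]$.

Non-empty closed $\eps$-systems exist, by Theorem \ref{bounding} applied to the boundary of a ladder. We deduce from Step 2 that $\alpha=[Z_0]$ for some non-empty closed $\eps$-system $Z_0$.

\medskip
\noindent\textbf{Step 4: connectedness.} Choose boundary loops $c_1,\dots,c_j$, one in each maximal linked part of $Z_0$, and set $c_0=c_1\kappa^{-1}$. For each $i\neq1$, Proposition \ref{ladder} gives a $C\eps$-framed ladder whose rims cover $c_1$ and $c_i$. Let $P$ be the sum of these ladders. By Theorem \ref{bounding}, $P$ is part of a closed $C\eps$-system. Let $T$ be the maximal linked part of that system containing $P$. It is closed as well.

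The system $T$ involves all the loops $c_i$, and $T^*$ involves $c_0\kappa=c_1$. Hence $Z_0+T+T^*$ is closed and linked, and its class is $\alpha$. We conclude by Lemma \ref{glue}.
\end{proof}

\subsection{Minimal surfaces}

\begin{proof}[Proof of Theorem \ref{homology}]
Let $S$ be a closed connected $\eps$-surface representing a positive multiple of $\alpha$, with $\eps$ as small as we like. By Lemma \ref{inject}, $f$ is $\pi_1$-injective. Smooth the framing by Lemma \ref{oper}(3), which does not change the homotopy class of $f$. On each unit ball of $\tilde S$, the lift of $f$ is now $C\eps$-close in the $C^4$ norm to an isometric parametrisation of a real plane. In particular $f$ is an immersion.

For a small normal vector field $\nu$, take the mean curvature vector of $\exp_f\nu$, transport it back to $f$, and project it to the normal bundle. Call the result $\mathcal H(\nu)$. It vanishes exactly when $\exp_f\nu$ is minimal. Write $\|\cdot\|_j$ for the $C^{j,1/2}$ norm, computed on unit balls of $\tilde S$. Then
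$$\mathcal H(\nu)=\mathcal H(0)+J\nu+Q(\nu),$$
where $\|\mathcal H(0)\|_0\leq C\eps$, $Q(0)=0$, and
$$\|Q(\nu)-Q(\nu')\|_0\leq C(\|\nu\|_2+\|\nu'\|_2)\,\|\nu-\nu'\|_2 .$$
The Jacobi operator is $J=\Delta^\perp+\mathcal R$. The symmetric endomorphism $\mathcal R$ is the sum of a curvature term and a term quadratic in the second fundamental form. As the sectional curvature is at most $-1$, we have $\mathcal R\leq-2+C\eps^2\leq-1$.

At a maximum of $|\nu|$ we have $\langle\Delta^\perp\nu,\nu\rangle\leq0$. Hence $\sup|\nu|\leq\sup|J\nu|$. The self-adjoint elliptic operator $J$ is thus invertible, and the interior Schauder estimates give $\|\nu\|_2\leq C\|J\nu\|_0$, with $C$ independent of $S$.

For small $\eps$, the map $\nu\mapsto-J^{-1}(\mathcal H(0)+Q(\nu))$ is therefore a contraction of a ball of radius $C\eps$. Its fixed point gives a minimal immersion homotopic to $f$, which is smooth by elliptic regularity. It is $C\eps$-close to $f$ in the $C^2$ norm, so it satisfies (3) with $C\eps$ in place of $\eps$.
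\end{proof}

\begin{proof}[Proof of Theorem \ref{lagrangian}]
We use the following theorem of Wolfson \cite{Wo1}: \textit{in a K\"ahler--Einstein surface of negative scalar curvature, a closed immersed minimal surface with no complex tangent plane is Lagrangian.}

A ball quotient is such a K\"ahler--Einstein surface, and the real planes of $\HdC$ are Lagrangian. For small $\eps$, the minimal surface given by Theorem \ref{homology} has no complex tangent plane, by (3). It is therefore Lagrangian.
\end{proof}

\section{Remarks and comments}\label{remarks}

\subsection{Closed geodesics}

The other main result of \cite{LM}, on null-homologous curves, extends as well.

\begin{prop}
Let $\gamma_1,\dots,\gamma_j$ be oriented closed geodesics of $M$ with distinct images, whose sum is zero in $H_1(M,\Q)$. There is a compact oriented surface mapping to $M$, $\pi_1$-injectively on each component, whose boundary covers all the $\gamma_i$ positively and with the same total degree.
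\end{prop}

\begin{proof}
Let $x\in\F$ be a frame tangent to $\gamma_i$, and let $\ell$ be the length of $\gamma_i$. Then $xa_\ell=xh$ with $h$ in the compact group $K\cap L$. Some power $h^k$ equals $\exp(V)$, with $V$ as small as we like. The loop $t\mapsto xa_t\exp(-tV/k\ell)$ projects to $\gamma_i^k$. After a slight reparametrisation, it is a $\delta$-loop of rational length. Give it the weight $1/k$, and apply Theorem \ref{bounding} and Lemmas \ref{glue} and \ref{inject}.
\end{proof}

\subsection{Quotients of the bidisc}

The other compact locally symmetric K\"ahler--Einstein surfaces of negative scalar curvature are the quotients of $\Hd\times\Hd$. For these, \textit{every rational Lagrangian class has a positive multiple represented by a possibly disconnected minimal Lagrangian surface}. By transfer, it suffices to treat a torsion-free cocompact lattice in $G=\mathrm{PSL}(2,\R)^2$.

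Take for $H$ the graph of conjugation by a reflection. It preserves a totally geodesic Lagrangian plane. The flow $a_t$ is again mixing, and $\mathrm{ad}\,\xi$ has integer eigenvalues. The kernel in Lemma \ref{bundle} is now spanned by the area forms $\omega_1,\omega_2$ of the two factors. With this change, Sections \ref{framed} to \ref{secbounding} apply as they stand, and they do not use $\kappa$.

A closed $\eps$-surface satisfies $\int(\omega_1+\omega_2)=0$, by the argument of Step 1 of Proposition \ref{represent}. It satisfies $\int(\omega_1-\omega_2)\neq0$, because this form restricts to an area form on the plane. So Step 2 shows again that closed $\eps$-surfaces span the Lagrangian classes. The curvature term of the Jacobi operator of the plane is negative definite, so these surfaces can be deformed to minimal Lagrangian ones as above. Reversing the orientation of some components takes care of the signs.

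\subsection{What remains open}

Our surfaces are immersed, and we have no bound on the multiple of $\alpha$ that they represent. We do not know whether every integral Lagrangian class of a ball quotient is itself represented by a minimal Lagrangian surface. The proof also depends on the homogeneous structure, through the invariant measure on triangles. It says nothing about K\"ahler--Einstein surfaces that are not locally symmetric.

\end{document}
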